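\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\loom}{\mathcal{L}}
\newcommand{\discs}{\mathcal{D}}
\newcommand{\Mod}{\operatorname{Mod}}

\title{Random links do not admit veering triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the exterior of a random plat with at least three bridges admits no veering triangulation, with probability tending to one. We also find a tangle that cannot occur in a link with a veering exterior, and deduce that such knots are exponentially rare among prime alternating diagrams. These results come from a new obstruction: the fundamental group of a veering manifold acts acylindrically on a hyperbolic graph, with universal constants, and nontrivial commutators with peripheral elements have translation length at least $1/4$.
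\end{abstract}

\maketitle

\section{Introduction}

A veering triangulation \cite{agol} is a finite record of a pseudo-Anosov flow that has no perfect fits and whose singular orbits lie in the cusps. A cusped hyperbolic three-manifold admits only finitely many \cite{btz}, and the censuses suggest that it usually admits none. Schmalian and Schleimer--Segerman found the first manifolds with none; see \cite[\S1]{hall}. Hall \cite{hall} then gave an obstruction that applies to about $23\%$ of the census up to eleven tetrahedra, and to an explicit infinite family. These results leave open whether veering manifolds are rare in an asymptotic sense. We prove that they are, in two standard models of knots and links.

Call a manifold \emph{veering} if it admits a veering triangulation, and call a link veering if its exterior is. Let $S$ be a sphere with an even number of punctures. For $w\in\Mod(S)$, let $L(w)$ be the link obtained by gluing two trivial tangles by $w$. This is the plat closure of a braid representing $w$.

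\begin{thm}\label{thm:random}
Suppose that $S$ has at least six punctures. Let $\mu$ be a finitely supported probability measure whose support generates $\Mod(S)$ as a semigroup, and let $(w_n)$ be the associated random walk. Then the probability that $L(w_n)$ is veering tends to zero as $n\to\infty$.
\end{thm}

These links are hyperbolic with probability tending to one \cite{im}. A definite proportion of them are knots, so the theorem also holds for random knots.

Our second result is local. Let $P(n_1,n_2,n_3)$ be the pretzel tangle formed from three vertical twist regions placed side by side, with $n_i$ signed crossings. When the $n_i$ are odd, each of its two strands joins the left side to the right side.

\begin{thm}\label{thm:tangle}
There is a constant $N$ with the following property. Let $n_1,n_2,n_3$ be odd, with $|n_i|\geq N$. Suppose that an oriented link in $S^3$ contains $P(n_1,n_2,n_3)$, with both strands on one component and both directed from left to right. Then the link is not veering.
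\end{thm}

\begin{thm}\label{thm:alternating}
Among rooted prime alternating knot diagrams with $n$ crossings, the proportion that represent veering knots decays exponentially in $n$.
\end{thm}

Hall's obstruction comes from an order on the cusps. It vanishes for bi-orderable groups, and among census knots he finds it only for L-space knots \cite[\S\S2, 5]{hall}. Ours is geometric. A veering triangulation of $M$ has a \emph{loom space}, a plane with two transverse foliations. Joining any two points that share a leaf gives the \emph{leaf graph} $Y$. We show that $Y$ is hyperbolic and that $\pi_1(M)$ acts on it acylindrically, with constants independent of $M$. Write $\tau$ for stable translation length on $Y$. The main technical step is the following gap.

\begin{thm}\label{thm:gap}
Suppose that $M$ is veering. Let $a,b\in\pi_1(M)$ be nontrivial elements that fix distinct cusps $p,q$, and suppose that $b$ is conjugate to $a^{-1}$. Then $\tau(ab)\geq 1/4$. Moreover, $\tau(ab)\geq\epsilon\, d(p,q)$ for a universal constant $\epsilon>0$.
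\end{thm}

A loop around two oppositely directed strands of a knot is such a product $ab$. On the other hand, we show that heavy twisting along this loop, in suitable surroundings, forces its translation length to be small. A long random word contains such a twist.

Our argument needs oppositely directed strands. So we do not treat random closed braids, mapping tori or Heegaard splittings. We also do not decide whether every cusped hyperbolic manifold has a veering finite cover.

Several tools are adapted from earlier work. The leaf graph is an analogue of Hagen's contact graph \cite{hagen}, and Barthelm\'e, Mann, Paulet and Zalloum have studied related graphs for bifoliated planes. The proof of acylindricity is in the spirit of \cite{bbfs}. Lemma~\ref{lem:double} follows Otal's proof of the double limit theorem \cite{otal}. Controlling a random manifold by drilling and refilling curves is an idea of Feller--Sisto--Viaggi \cite{fsv}. The count for Theorem~\ref{thm:alternating} is a standard pattern argument; compare \cite{chapman}.

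\medskip
\textbf{Outline.} We introduce the leaf graph in Section~\ref{sec:graph} and prove Theorem~\ref{thm:gap} in Section~\ref{sec:gap}. In Section~\ref{sec:twisting} we turn the gap into an obstruction for homomorphisms from a surface group. The applications to links are in Section~\ref{sec:applications}.

\section{Loom spaces and the leaf graph}\label{sec:graph}

We recall what we need about loom spaces. We then build a graph whose coarse geometry is controlled by universal constants.

\subsection{Loom spaces}
As in \cite{hall}, manifolds are oriented and veering triangulations are transverse. Fix a veering triangulation of $M$ and set $G=\pi_1(M)$. Then $M$ is hyperbolic \cite{hrst}.

Let $\loom$ be the loom space and $\Delta$ its set of cusps \cite{loom,fss}. The group $G$ acts on $\loom$, preserving the orientation, the stable foliation and the unstable foliation. The cusp stabilisers are the peripheral subgroups. In particular, an element that fixes two cusps is trivial. We regard a cusp as a point of each leaf that ends at it. No leaf contains two cusps.

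We use the following facts from \cite{loom,fss}; see also \cite[\S3]{hall}.

\begin{enumerate}
\item[(L1)] The leaves at a cusp $r$ form a bi-infinite sequence, alternately stable and unstable. They cut $\loom$ into \emph{orthants}, which we number counterclockwise by $\mathbb Z$. For a cusp $u\neq r$, let $x_r(u)$ be the number of the orthant containing $u$. Each orthant contains an \emph{edge rectangle}: a product rectangle with $r$ at one corner and a cusp at the opposite corner. Every point of $\loom$ lies in a rectangle with a cusp on each side.

\item[(L2)] A \emph{loom geodesic} is a path made of finitely many leaf segments that meets each leaf in a connected set. If it starts at a cusp, it stays in one closed orthant of that cusp. Distinct cusps $u,v$ are joined by a unique leftmost loom geodesic. It passes through finitely many cusps and turns once between consecutive ones. It passes through $r\neq u,v$ exactly when $x_r(v)-x_r(u)$ equals $2$ or has absolute value at least $3$.

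\item[(L3)] An element $a\neq1$ fixing a cusp $p$ shifts the orthants at $p$ by an even integer, its \emph{rotation}. Rotation is invariant under conjugation. If it is zero, then $a$ is a power of the degeneracy slope. In that case, one of $a^{\pm1}$ moves every point of the unstable leaves at $p$ away from $p$, and every point of the stable leaves at $p$ towards $p$.
\end{enumerate}

The last sentence of (L2) comes from the description of the union of all loom geodesics from $u$ to $v$ as a chain of discs. The cusps with difference at least $3$ in absolute value are where the discs meet. Those with difference $\pm2$ lie on one side of a disc, determined by the sign.

Let $\Lambda(u,v)$ be the ordered list of cusps on the leftmost loom geodesic, including $u$ and $v$. By (L2), an interior term $r$ precedes another term $r'$ exactly when $x_r(r')=x_r(v)$.

\subsection{The leaf graph}
\begin{defn}
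The \emph{leaf graph} $Y$ has vertex set $\loom\cup\Delta$. Two vertices are adjacent if they lie on a common leaf. We write $d$ for its metric, and set $\tau(g)=\lim_n d(y,g^ny)/n$.
\end{defn}

Every vertex is within distance two of a cusp. Consecutive terms of $\Lambda(u,v)$ are at distance at most two. Also $d(y,g^ny)\geq n\tau(g)$ for all $y$ and all $n\geq0$.

\begin{lemma}\label{lem:separate}
Let $r,u,v$ be cusps with $x_r(u)\neq x_r(v)$. Then every path in $Y$ from $u$ to $v$ has a vertex within distance two of $r$, and
\[d(u,r)+d(r,v)\leq d(u,v)+3.\]
\end{lemma}
\begin{proof}
Realise the path by leaf segments. One of them contains a point $w$ on a leaf of $r$, so $d(w,r)\leq1$. Subdividing at $w$ adds at most one to the length.
\end{proof}

\begin{lemma}
The graph $Y$ is $\delta$-hyperbolic for a universal $\delta$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a geodesic in $Y$, and let $\gamma'$ be any path with the same ends. Choose cusps $u,v$ within distance two of these ends. We may assume that $u\neq v$. By Lemma~\ref{lem:separate}, each term of $\Lambda(u,v)$ is within distance four of both paths. The terms advance in bounded steps, so $\gamma$ lies in a bounded neighbourhood of $\Lambda(u,v)$, and hence of $\gamma'$. Thus triangles are uniformly thin.
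\end{proof}

\subsection{Acylindricity}
We use acylindricity in the following form.

\begin{prop}\label{prop:acyl}
There is a universal constant $C$ such that, for all $\kappa\geq1$:
\begin{enumerate}
\item[(i)] If $g,h\in G$ each move both $y$ and $y'$ by at most $\kappa$, and $d(y,y')\geq C\kappa$, then $g$ and $h$ commute.
\item[(ii)] If $a\neq1$ fixes a cusp $p$ and moves $y$ by at most $\kappa$, then $d(p,y)<C\kappa$.
\end{enumerate}
\end{prop}
\begin{proof}
After adjusting $C$, we may assume that the two points are cusps $u$ and $v$, with $u=p$ in (ii). Set $D=d(u,v)$. Write $\Lambda(u,v)=(r_0,\dots,r_m)$ and $f_i=d(u,r_i)$. Then $|f_{i+1}-f_i|\leq2$, and Lemma~\ref{lem:separate} gives $f_i\leq f_j+3$ for $i<j$.

Let $I(t)$ be the interval of indices from the first $i$ with $f_i\geq t$ to the last with $f_i\leq D-t$. If $i\in I(t)$, then $t-3\leq f_i\leq D-t+3$. So $r_i$ is at distance at least $t-3$ from both $u$ and $v$.

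Suppose that $g$ moves $u$ and $v$ by at most $\kappa$, and that $t\geq\kappa+6$. For $i\in I(t)$, Lemma~\ref{lem:separate} gives
\[x_{r_i}(g^{-1}u)=x_{r_i}(u),\qquad x_{r_i}(g^{-1}v)=x_{r_i}(v).\]
By (L2), these cusps $r_i$ also occur in $\Lambda(g^{-1}u,g^{-1}v)$, in the same order. So $g$ induces an increasing map $I(t)\to I(t-\kappa-3)$. The same holds for $g^{-1}$.

Now take $t=2\kappa+9$. The map induced by $g$ skips no index, since $g^{-1}$ would send a skipped index strictly between two consecutive ones. Hence $g$ acts on $I(t)$ by a translation.

Suppose that $D/\kappa$ is large, and choose $i$ with $|f_i-D/2|\leq2$. In (i), each of $g^{\pm1}$ and $h^{\pm1}$ changes distance to $u$ by at most $\kappa$. So the four letters of $[g,h]$, applied in turn, keep $i$ and $i+1$ inside $I(t)$. The translations cancel. Thus $[g,h]$ fixes $r_i$ and $r_{i+1}$, and is trivial.

In (ii), $a$ preserves distance to $u$. So all of its powers keep $i$ inside the finite interval $I(t)$. The translation is therefore zero, and $a$ fixes both $p$ and $r_i$. This is a contradiction.
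\end{proof}

\section{The translation gap}\label{sec:gap}

We prove Theorem~\ref{thm:gap} by finding an axis for $ab$ in a leaf space, and showing that no transverse leaf can follow this axis for long.

\subsection{Leaf trees}
Form $T$ from $\loom\cup\Delta$ by collapsing each stable leaf to a point. All stable leaves at a cusp collapse together with that cusp. Since leaves separate $\loom$, the space $T$ is a tree: any two points are joined by a unique arc, and a path that never backtracks is embedded. The arc between two cusps is the image of a loom geodesic. Define $T'$ in the same way by collapsing unstable leaves.

A point of $T$ that is not a cusp has two directions. The directions at a cusp $r$ correspond to the unstable leaves at $r$. Call two directions \emph{adjacent} if a single stable leaf at $r$ separates them. The adjacency graph is a line. An unstable leaf embeds in $T$. When it passes through $r$, it crosses exactly one stable leaf at $r$, and it turns between the corresponding adjacent directions.

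Let $A$ be a line or ray in $T$, and let $J\subset A$ be an arc. An unstable leaf \emph{follows} $J$ if its image contains a neighbourhood of $J$ in $A$.

\begin{lemma}\label{lem:axis}
Suppose that $c\in G$ translates a line $A\subset T$. Suppose that no unstable leaf follows some compact arc $J$ contained in three consecutive fundamental domains of $A$. Then $\tau(c)\geq1/4$.
\end{lemma}
\begin{proof}
Parametrise $A$ so that $c$ is the unit translation. An interval of length greater than four contains a translate of $J$ in its interior. So each unstable leaf meets $A$ in an interval of length at most four. If $y$ projects to $A$, then a path in $Y$ from $y$ to $c^ny$ covers an interval of length $n$. Its stable edges project to points, so it has at least $n/4$ edges.
\end{proof}

The next lemma is where the abundance of cusps enters.

\begin{lemma}\label{lem:period}
Suppose that $a$ has rotation zero at $p$ and moves the unstable leaves away from $p$. Let $\upsilon$ be one of these leaves, and let $R\subset T$ be its image.
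\begin{enumerate}
\item[(i)] Let $t\in R-\{p\}$. If an unstable leaf follows $(t,at]\subset R$, then its image contains $(p,t]$.
\item[(ii)] The ray $R$ is not contained in the arc from $p$ to another cusp.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m\neq\upsilon$ follow $(t,at]$. It lies on one side of $\upsilon$. Let $Q$ be an edge rectangle at $p$ in the orthant next to $\upsilon$ on that side, with opposite corner $s$. The stable side of $Q$ at $s$ meets $\upsilon$, so $s\in R$. Translating $Q$ by a power of $a$, we may assume that $s\in(t,at]$.

The leaves $m$ and $\upsilon$ make the same turn at $s$, so they cross the same stable leaf at $s$. By the choice of side, $m$ crosses it between $s$ and $\upsilon$. Hence $m$ crosses all of $Q$. Its image therefore contains $(p,s)$, which proves (i).

Suppose that (ii) fails. A loom geodesic has finitely many segments, so one compact segment covers a terminal part of $R$. This segment lies in a leaf $m\neq\upsilon$. By the argument above, $m$ crosses $a^kQ$ for all large $k$. But the stable sides of these rectangles at $p$ shrink to $p$, a contradiction.
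\end{proof}

\subsection{Finding the axis}
Let $a,b,p,q$ be as in Theorem~\ref{thm:gap}, and set $c=ab$. Define the \emph{zigzag} of $(a,b)$ by
\[z_{2j}=c^jq,\qquad z_{2j+1}=c^jp.\]
Note that $z_{-1}=b^{-1}p$ and $z_2=aq$.

\begin{claim}\label{claim:rotating}
If $a$ has nonzero rotation, then $\tau(c)\geq1/4$.
\end{claim}
\begin{proof}
Let the rotation of $a$ be $2s$, so that of $b$ is $-2s$. At $z_1$, the direction towards $z_2$ is obtained from that towards $z_0$ by a shift of $s$. At $z_0$ and $z_2$, the corresponding shift is $-s$. So the arcs $[z_j,z_{j+1}]$ join without backtracking to form an axis for $c$.

Suppose that an unstable leaf $m$ follows $[z_0,z_2]$. It crosses a stable leaf at each of $z_0,z_1,z_2$. It passes $z_1$ in one rotational sense, and $z_0$ and $z_2$ in the other. So $z_1=p$ lies on one side of $m$, while $z_0$ and $z_2$ lie on the other.

Join $z_0$ to $z_2$ along their two stable leaves and $m$. The unstable leaves at $p$ stay on their own side of $m$, so this path meets the leaves of $p$ exactly once. Hence $x_p(z_2)-x_p(z_0)=\pm1$. But this difference is $2s$. Now apply Lemma~\ref{lem:axis}.
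\end{proof}

From now on, suppose that $a$ and $b$ have rotation zero. Replacing $(a,b)$ by $(a^{-1},b^{-1})$ does not change $\tau(c)$. So we may assume that $a$ moves unstable leaves away from $p$. Since $b^{-1}$ is conjugate to $a$, it moves unstable leaves away from $q$. This setup has two symmetries:
\begin{itemize}
\item exchange $(p,a)$ with $(q,b^{-1})$, which inverts $c$;
\item exchange the two foliations, and replace $(a,b)$ by $(a^{-1},b^{-1})$.
\end{itemize}

Let $\upsilon_p$ and $\sigma_p$ be the unstable and stable leaves bounding the orthant of $p$ that contains $q$. Define $\upsilon_q$ and $\sigma_q$ likewise. Let $R_p,R_q\subset T$ be the images of $\upsilon_p,\upsilon_q$. Let $R_p',R_q'\subset T'$ be the images of $\sigma_p,\sigma_q$.

Order the arc $I=[p,q]\subset T$ from $p$ to $q$. At $w\in I$, write $w^-$ and $w^+$ for the directions towards $p$ and $q$. By Lemma~\ref{lem:period}(ii),
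\[R_p\cap I=[p,y],\qquad R_q\cap I=[y',q]\]
for some $y\neq p$ and $y'\neq q$.

\begin{claim}\label{claim:disjoint}
If $R_p\cap R_q$ has at most one point, then $\tau(c)\geq1/4$.
\end{claim}
\begin{proof}
Here $y\leq y'$, and both are interior to $I$. Consider the path that runs from $b^{-1}y'$ to $y'$ along $R_q$, then to $y$ along $I$, then to $ay$ along $R_p$, and then to $ay'$ along $aI$. It does not backtrack, and it arrives at $ay'=c(b^{-1}y')$ from the direction $a(y'^-)$. Its $c$-translate begins with $a[y',by']$, in the direction $a(y'^+)$. So the translates form an axis.

Let $f$ be the direction in which $R_p$ leaves $I$ at $y$. Then $f$ is adjacent to $y^-$. The axis turns at $y$ from some direction $e$ to $f$. If $y<y'$, then $e=y^+$. If $y=y'$, then $e$ is the direction in which $R_q$ leaves $I$, which is adjacent to $y^+$. At $ay$, the axis turns from $a(y^-)$ to $a(y^+)$.

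If both turns were between adjacent directions, then the adjacency graph at $y$ would contain a cycle of length three or four. So one of the turns is made by no unstable leaf. Apply Lemma~\ref{lem:axis}.
\end{proof}

\begin{claim}\label{claim:overlap}
If $y'<y$ and $(y',y)\neq(p,q)$, then $\tau(c)\geq1/4$.
\end{claim}
\begin{proof}
By the first symmetry, assume that $y'\neq p$. Let $J$ run from $b^{-1}y'$ to $y'$ along $R_q$, and then to $ay'$ along $R_p$. As before, the translates of $J$ form an axis. At $y'$ it arrives from the direction in which $R_q$ leaves $I$, which is neither $y'^-$ nor $y'^+$. At $ay'$ it leaves in the direction $a(y'^+)$. This is the direction of $R_p$, since $y'<y$.

So a leaf that follows $J$ also follows $(y',ay']\subset R_p$. By Lemma~\ref{lem:period}(i), its image contains $(p,y']$. The image then has three directions at $y'$, which is absurd. Apply Lemma~\ref{lem:axis}.
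\end{proof}

\begin{claim}\label{claim:edge}
If $y'=p$ and $y=q$, then $\tau(c)\geq1/4$.
\end{claim}
\begin{proof}
In this case $\upsilon_q$ crosses $\sigma_p$, and $\upsilon_p$ crosses $\sigma_q$. These conditions are preserved by the second symmetry. In particular, $R_p'\cap R_q'$ is the arc $I'$ from $p$ to $q$ in $T'$.

Both $a^{-1}q$ and $bp$ are interior to $I$. We first show that
\begin{equation}\label{eq:stable}
a^{-1}q\leq bp\quad\text{in }I.
\end{equation}
The leaf $b\upsilon_p$ starts at $bp$ and covers $[bp,q]$. It leaves $q$ in the same direction as $R_p$, because $b$ fixes all directions at $q$. If $bp<a^{-1}q$, then this leaf follows $(a^{-1}q,q]\subset R_p$. By Lemma~\ref{lem:period}(i) it extends back to $p$, although it starts at $bp$. This proves \eqref{eq:stable}. The second symmetry now gives
\begin{equation}\label{eq:unstable}
aq\leq b^{-1}p\quad\text{in }I'.
\end{equation}

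The arc $[b^{-1}p,p]\subset R_q$ has $c$-translate $[p,abp]\subset R_p$. So its translates form an axis $A$. By \eqref{eq:stable}, $q\in(p,cp]$. It follows that $A$ contains $J=[b^{-1}p,aq]$, and that $J\subset[c^{-1}p,c^2p]$. The axis turns at $p$ as $R_q$ does, and at $q$ as $R_p$ does.

Suppose that a leaf $m$ follows $J$. Then $m$ crosses $\sigma_p$ and $\sigma_q$, so it is a point of $I'$. It also crosses $c^{-1}\sigma_p=b^{-1}\sigma_p$ and $c\sigma_q=a\sigma_q$. The ray $b^{-1}R_p'$ starts at $b^{-1}p\in I'$ and runs through $q$. The ray $aR_q'$ starts at $aq\in I'$ and runs through $p$. Hence $b^{-1}p<m<aq$ in $I'$, contradicting \eqref{eq:unstable}. Apply Lemma~\ref{lem:axis}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Claims~\ref{claim:rotating}--\ref{claim:edge} leave one case: $y=y'$, and $R_p$ and $R_q$ leave $I$ in the same direction. That direction is adjacent to both $y^-$ and $y^+$, so these two are not adjacent to each other. Hence no unstable leaf meets both $\sigma_p$ and $\sigma_q$. So $R_p'\cap R_q'$ has at most one point, and Claim~\ref{claim:disjoint} applies after exchanging the foliations. Thus $\tau(c)\geq1/4$ in every case.

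For the second statement, take a geodesic in $Y$ from $p$ to $q$, and its image under $a$. They stay close up to distance $(q\mid aq)_p$ from $p$, where this denotes the Gromov product. So $a$ moves a vertex at about that distance from $p$ by a bounded amount. By Proposition~\ref{prop:acyl}(ii), the product is universally bounded. The same holds at $q$, and so at every term of the zigzag.

By hyperbolicity, there is a universal $D_0$ such that $\tau(c)\geq d(p,q)$ whenever $d(p,q)\geq D_0$. For smaller distances, use $\tau(c)\geq1/4$.
\end{proof}

\section{Twisting on a surface}\label{sec:twisting}

Let $S$ be a sphere with at least six punctures, and set $H=\pi_1(S)$. Fix a complete hyperbolic metric of finite area, and realise essential simple closed curves as geodesics. Let $c$ be a curve that cuts off two punctures. Choose loops $a,b$ around these punctures with $c=ab$.

Write $T_\gamma$ for the Dehn twist about $\gamma$, and $d_\gamma$ for distance in the annular complex of $\gamma$ \cite{mm}. We need two standard properties, for fixed crossing curves $\gamma$ and $\beta$. If $d_\gamma(\alpha,\beta)$ is large, then $\alpha$ passes close to every point of $\gamma$. Also, for any $\alpha$ crossing $\gamma$, at most $2R+10$ integers $j$ satisfy $d_\gamma(T_\gamma^j\alpha,\beta)<R$.

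\begin{prop}\label{prop:window}
There are curves $\gamma^-,\gamma^+$ that fill $S$, a finite set $F\subset H-\{1\}$ and a number $R$ with the following property. No homomorphism $\rho$ from $H$ to the fundamental group of a veering manifold satisfies all of these conditions:
\begin{enumerate}
\item $\rho$ sends loops around punctures to peripheral elements, and $\rho(b)$ is conjugate to $\rho(a)^{-1}$;
\item $\rho$ kills no element of $F$;
\item $\rho$ kills curves $\alpha^-$ and $\alpha^+$ with $d_{\gamma^\pm}(\alpha^\pm,\gamma^\mp)\geq R$.
\end{enumerate}
\end{prop}

The proof uses a version of the double limit theorem for leaf graphs. Fix a minimal filling lamination $\lambda$ on $S$.

\begin{lemma}\label{lem:double}
Let $M_k$ be veering, with leaf graph $Y_k$. Let $\rho_k\colon H\to\pi_1(M_k)$ send loops around punctures to peripheral elements. Suppose that each nontrivial element of $H$ survives for all large $k$. Suppose that $\rho_k$ kills curves $\alpha_k$ and $\beta_k$, whose Hausdorff limits $\alpha$ and $\beta$ contain $\lambda$ and $c$ respectively.

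Then, after passing to a subsequence, there are $y_k\in Y_k$ such that $d(y_k,\rho_k(g)y_k)$ is bounded in $k$ for each $g\in H$.
\end{lemma}
\begin{proof}
Choose a vertex $y_k$ that minimises the largest displacement $s_k$ of a fixed finite generating set. Suppose that $s_k\to\infty$. The $Y_k$ are uniformly hyperbolic, so rescaling by $s_k$ and taking an ultralimit gives an action of $H$ on a pointed real tree $(X,o)$ with no global fixed point \cite{bestvina,paulin}. Loops around punctures are elliptic.

If $g$ and $h$ fix an arc of $X$, then Proposition~\ref{prop:acyl}(i) gives $\rho_k([g,h])=1$ for arbitrarily large $k$. Hence $[g,h]=1$. So arc stabilisers are abelian. By Skora's theorem \cite{skora}, the minimal subtree of such an action is dual to a compactly supported measured lamination $\nu\neq0$ on $S$.

If the support of $\nu$ is not $\lambda$, then it crosses $\lambda$. Every leaf of $\alpha$ accumulates on $\lambda$, and so crosses $\nu$. If the support is $\lambda$, then every leaf of $\beta$ crosses $\nu$, since no minimal sublamination of $\beta$ equals $\lambda$. The rest of the argument is the same in the two cases, so suppose that every leaf of $\alpha$ crosses $\nu$.

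All simple closed geodesics lie in a compact part of $S$. For each point $x$ in its preimage in $\widetilde S$, choose $g_x\in H$ taking a base point to within bounded distance of $x$. There is $B>0$ such that
\[\bigl|d_X(g_xo,g_{x'}o)-\nu([x,x'])\bigr|\leq B\]
for all such $x,x'$. Enlarge $B$ so that it also bounds the atoms of $\nu$. By compactness, there is $\ell$ such that every segment of length $\ell$ in $\alpha$ has measure greater than $10B$. The same then holds in $\alpha_k$ for large $k$.

Mark points at spacing $\ell$ along a lift of $\alpha_k$, and let $(g_i)$ be the corresponding elements of $H$. Consecutive points $g_io$ are at distance at least $9B$, and consecutive triples have Gromov product at most $2B$. The elements $g_i^{-1}g_{i\pm1}$ lie in a finite set independent of $k$. So, for some arbitrarily large $k$, the points $\rho_k(g_i)y_k$ have consecutive distances at least $8Bs_k$ and Gromov products at most $3Bs_k$.

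These points form a quasigeodesic in $Y_k$. Since $(g_i)$ stays within bounded word distance of the powers of $\alpha_k$, the element $\rho_k(\alpha_k)$ is loxodromic. But it is trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Write $H=H_1*_{\langle c\rangle}H_2$ with $H_1=\langle a,b\rangle$. Let $\phi$ be the automorphism that fixes $H_1$ and conjugates $H_2$ by $c$. It represents a Dehn twist about $c$.

Choose curves $\gamma_k$ whose Hausdorff limit contains $\lambda$. They cross $c$ at angles bounded below. So every Hausdorff limit of $\phi^{k}\gamma_k$, or of $\phi^{-k}\gamma_k$, contains $c$. Set $\gamma_k^-=\gamma_k$ and $\gamma_k^+=\phi^k\gamma_k$. These fill $S$ for large $k$, since no lamination is disjoint from both $\lambda$ and $c$.

Let $F_k$ consist of the nontrivial elements of word length at most $k$, together with their images under $\phi^k$. Choose $R_k$ so large that condition (3) places $\gamma_k^\pm$ in the $1/k$-neighbourhood of $\alpha^\pm$, and places $\phi^{-k}\gamma_k^\pm$ in the $1/k$-neighbourhood of $\phi^{-k}\alpha^\pm$.

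If the proposition fails, there is a homomorphism $\rho_k$ satisfying (1)--(3) for each large $k$. After passing to a subsequence, Lemma~\ref{lem:double} applies both to $\rho_k$ and to $\rho_k\phi^k$. Let $y_k$ and $y_k'$ be the resulting points.

The elements $\rho_k(a)$ and $\rho_k(b)$ move both $y_k$ and $y_k'$ by bounded amounts, and do not commute for large $k$. By Proposition~\ref{prop:acyl}(i), $d(y_k,y_k')$ is bounded. In the same way, two noncommuting elements of $H_2$ show that $d(y_k,\rho_k(c)^{-k}y_k')$ is bounded. Hence $k\,\tau(\rho_k(c))$ is bounded.

On the other hand, $\rho_k(a)$ and $\rho_k(b)$ fix distinct cusps, since they do not commute. So Theorem~\ref{thm:gap} gives $\tau(\rho_k(c))\geq1/4$, a contradiction.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Random plats}
Let $S$ now have an even number of punctures. Let $\discs$ be the set of curves in $S$ that bound discs in the exterior of the standard trivial tangle, and let $d_S$ be distance in the curve graph. If $w=uv$, then $L(w)$ has a bridge sphere with disc sets $u^{-1}\discs$ below and $v\discs$ above.

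Let $c$, $\gamma^\pm$, $F$ and $R$ be as in Proposition~\ref{prop:window}. Fix $u,v\in\Mod(S)$ such that
\begin{equation}\label{eq:distance}
d_S(\gamma^-,u^{-1}\discs)\geq3,\qquad d_S(\gamma^+,v\discs)\geq3.
\end{equation}
Write the exterior of $L(uv)$ as $W^-\cup(S\times[-1,1])\cup W^+$, where the $W^\pm$ are the tangle exteriors. Drill out $\gamma^-\times\{-1\}$ and $\gamma^+\times\{1\}$ to obtain a manifold $M^\circ$.

\begin{lemma}\label{lem:drilled}
The manifold $M^\circ$ is irreducible and atoroidal, and the group $H=\pi_1(S\times\{0\})$ injects into $\pi_1(M^\circ)$.
\end{lemma}
\begin{proof}
The three pieces are handlebodies, glued along the surfaces $S-\gamma^\pm$. These surfaces are incompressible by \eqref{eq:distance}. This gives irreducibility and injectivity.

Make an incompressible torus meet the gluing surfaces minimally. It is cut into incompressible annuli, none parallel into a gluing surface. We show that each is parallel to an annulus in $\partial M^\circ$. The parallelisms then join to show that the torus is peripheral.

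In the product, such an annulus is either vertical or parallel into $S\times\{\pm1\}$. A vertical one lies over a curve disjoint from both $\gamma^\pm$, and so surrounds a puncture. One of the other kind is parallel to the annulus along $\gamma^\pm$.

Now let $A$ be such an annulus in $W^\pm$, and suppose that it is not parallel to the annulus along $\gamma^\pm$. Take discs with boundary in $S$ that separate the strands. Either $A$ can be isotoped off these discs, or an outermost arc gives a boundary compression of $A$ along $S$. In the second case, compressing gives an essential disc disjoint from $A$, since $A$ is not parallel into $S$. So in both cases $\partial A$ is disjoint from a curve in the disc set.

By \eqref{eq:distance}, both components of $\partial A$ surround punctures. Thus in both cases $A$ lies in a ball containing a single trivial strand, and is parallel to the annulus along that strand.
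\end{proof}

\begin{lemma}\label{lem:fillings}
There is $B$, depending only on $\gamma^\pm$, $F$ and $R$, with the following property. Suppose that \eqref{eq:distance} holds, and that the two punctures inside $c$ are the ends of one strand of the lower tangle. Then there are sets $E^\pm\subset\mathbb Z$, each of size at most $B$, such that $L(uT_{\gamma^-}^iT_{\gamma^+}^jv)$ is not veering whenever $i\notin E^-$ and $j\notin E^+$.
\end{lemma}
\begin{proof}
The exterior of this link is a Dehn filling of $M^\circ$. Up to signs, the two slopes are the meridians plus $i\gamma^-$ and $j\gamma^+$. We may assume that some such filling is veering, and hence hyperbolic. Then $M^\circ$ is not Seifert fibred, so it is hyperbolic by Lemma~\ref{lem:drilled} and Thurston's hyperbolisation theorem.

We obtain a discrete faithful representation of $H$ in which the punctures and both $\gamma^\pm$ are parabolic. Since the $\gamma^\pm$ fill, Thurston's double limit theorem says that such representations lie in a compact set up to conjugacy \cite{thurston,otal}. So there is $K$, independent of $u$ and $v$, and a point $x\in\mathbb H^3$ that every element of $F$ moves by at most $K$. We may assume that $F$ contains two noncommuting elements.

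Let $U^\pm$ be the neighbourhoods of the drilled cusps on whose boundaries $\gamma^\pm$ has length $\eta$. By the Margulis lemma, if $\eta$ is small in terms of $K$, then they are embedded and disjoint. They also miss the $K$-ball about $x$, since otherwise all of $F$ would stabilise one horoball.

The filling slope on $\partial U^-$ has length at least $\eta|i-i_0|$ for some real $i_0$. So it is longer than $2\pi$ for all but boundedly many $i$. The same holds for $j$. When both slopes are this long, the Gromov--Thurston theorem gives a complete negatively curved metric on the filling that agrees with the hyperbolic metric outside $U^\pm$ \cite{bh}. The elements of $F$ remain geodesic loops at $x$, and so are nontrivial. This is condition (2) of Proposition~\ref{prop:window}.

Condition (1) holds because $a$ and $b$ are oppositely oriented meridians of one strand. Finally, fix $\alpha_0^-\in u^{-1}\discs$ and $\alpha_0^+\in v\discs$. They cross $\gamma^-$ and $\gamma^+$ respectively. The curves $T_{\gamma^-}^{-i}\alpha_0^-$ and $T_{\gamma^+}^{j}\alpha_0^+$ bound discs in the filling. They satisfy condition (3) for all but boundedly many $i$ and $j$.
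\end{proof}

We need one fact about random walks. Following Maher \cite{maher}, Ichihara--Ma \cite{im} show that the bridge distance $d_S(\discs,w_n\discs)$ tends to infinity in probability.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
For each pair $\pi$ of punctures, choose a curve $c_\pi$ that cuts off $\pi$. Let $\gamma_\pi^\pm$ be given by Proposition~\ref{prop:window}, and let $B$ be the largest of the constants from Lemma~\ref{lem:fillings}.

Since the support of $\mu$ generates as a semigroup, there are $\ell,D\geq1$ such that $\mu^{*\ell}$ gives positive mass to the identity and to $T_\gamma^D$, for every $\gamma$ among the $\gamma_\pi^\pm$. Indeed, let $D$ be the length of a nonempty word in the support that represents the identity, and pad with copies of that word.

Group the steps after time $\lfloor n/2\rfloor$ into blocks of length $\ell$. Sample each block in two stages. First give it a label: each of our curves $\gamma$ has the same small positive probability, and otherwise the label is blank. If the label is $\gamma$, a fair coin decides whether the block has product $1$ or $T_\gamma^D$. If it is blank, use the remaining part of the law $\mu^{*\ell}$.

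Fix $\theta>0$, and choose $r$ with $2B/\sqrt r<\theta$. Consider the following string of labels: for each pair $\pi$ in turn, $r$ copies of $\gamma_\pi^-$ and then $r$ copies of $\gamma_\pi^+$. There is $Q$ such that this string occurs among the first $Q$ blocks with probability at least $1-\theta$.

Condition on the labels, and on everything outside the first occurrence of the string. Dehn twists fix the punctures. So we can now choose a pair $\pi$ that is joined by a strand of the lower tangle, at every level within the string. Condition also on the coins for the other pairs. Then
\[w_n=u\,T_{\gamma_\pi^-}^{Di}\,T_{\gamma_\pi^+}^{Dj}\,v,\]
where $u$ and $v$ are fixed, and $i$ and $j$ are independent and binomial with parameters $r$ and $1/2$.

We have $u=u_0u_1$ and $v=v_1v_0$. Here $u_0$ and $v_0$ are the products of the steps before and after the $Q$ blocks, while $u_1$ and $v_1$ lie in a finite set independent of $n$. By the triangle inequality, \eqref{eq:distance} holds once $d_S(\discs,u_0\discs)$ and $d_S(\discs,v_0\discs)$ exceed a fixed constant. This event is independent of the $Q$ blocks, and its probability tends to one.

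On this event Lemma~\ref{lem:fillings} applies. Each value of $i$ or $j$ has probability at most $1/\sqrt r$. So the conditional probability that $L(w_n)$ is veering is at most $2B/\sqrt r<\theta$. The upper limit of the total probability is therefore at most $2\theta$, and $\theta$ was arbitrary.
\end{proof}

\subsection{Twist regions}
Adjacent twist regions give a relation that we can play directly against acylindricity.

\begin{proof}[Proof of Theorem~\ref{thm:tangle}]
Suppose that the link $L$ is veering, with group $G$. Use the Wirtinger presentation. Let $a,b$ be the meridians at the top of the first twist region, oriented so that $c_1=ab$ encircles it. The meridians at the top of the second region are then $b^{-1}$ and some $e$, and $c_2=b^{-1}e$ encircles that region. The strands in each region are oppositely directed and lie on one component. So $b$ is conjugate to $a^{-1}$, and $e$ is conjugate to $b$.

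We first check that none of the pairs $(a,b)$, $(b,e)$ and $(c_1,c_2)$ commutes. Let $\Sigma$ be the double branched cover of $L$. Its fundamental group has index two in the quotient of $G$ by the squares of the meridians. The tangle lifts to a Seifert fibred space $Z$ over a disc with cone points of orders $|n_1|,|n_2|,|n_3|$. The elements $c_1$ and $c_2$ project to generators of the first two cone point groups.

Either $\pi_1(Z)$ injects into $\pi_1(\Sigma)$, or a Dehn filling of $Z$ is a connected summand of $\Sigma$. In both cases, the subgroup generated by $c_1$ and $c_2$ maps to the group of a hyperbolic two-orbifold, where they become rotations of orders $|n_1|$ and $|n_2|$ about distinct points. So $c_1$ and $c_2$ do not commute. If $a$ and $b$ commuted, then $c_1$ would have order at most two in the quotient, which it does not. The same applies to $b$ and $e$.

Thus the cusps $p,q,s$ fixed by $a,b,e$ satisfy $p\neq q\neq s$. Set $D_1=d(p,q)$ and $D_2=d(q,s)$. Theorem~\ref{thm:gap} gives $\tau(c_i)\geq\epsilon D_i$.

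Passing down through a crossing replaces $(a,b)$ by $(aba^{-1},a)$ or by $(b,b^{-1}ab)$, according to its sign. This preserves $c_1$, and moves the pair of fixed cusps one step along the zigzag of $(a,b)$. Let $z$ be the cusp of the arc that joins the bottoms of the first two regions. Then $z$ lies $|n_1|$ steps from $q$ along the zigzag of $(a,b)$. It also lies $|n_2|$ steps from $q$ along the zigzag of $(b^{-1},e)$. Hence
\[d(q,z)\geq\bigl(\epsilon\lfloor N/2\rfloor-1\bigr)\max(D_1,D_2).\]
Each $c_i$ moves every term of its own zigzag by at most $2D_i$. In particular, this holds for $q$ and $z$. When $N$ is large, Proposition~\ref{prop:acyl}(i) implies that $c_1$ and $c_2$ commute, a contradiction.
\end{proof}

\subsection{Alternating knots}
A \emph{shadow} is a connected four-valent map on the sphere, rooted at an oriented edge. It is \emph{prime} if it is four-edge-connected. It is a \emph{knot shadow} if going straight at each crossing traces a single curve. A prime knot shadow supports exactly two alternating diagrams, which are mirror images. So it suffices to count shadows.

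\begin{proof}[Proof of Theorem~\ref{thm:alternating}]
Let $a_n$ be the number of prime knot shadows with $n$ crossings, and let $v_n$ be the number whose alternating knots are veering. The $a_n$ grow at most exponentially, as do the numbers of all planar maps.

Delete a crossing from each of two prime shadows, and glue the remaining discs together. The result is again prime. For knot shadows, the two strands in each disc join neighbouring endpoints, so a suitable gluing produces a knot shadow. We can recover the original pair after marking the four glued edges and the roots. Hence $a_ma_n\leq(m+n)^{C_1}a_{m+n-2}$ for some constant $C_1$. By the de Bruijn--Erd\H{o}s form of Fekete's lemma \cite{dbe}, $a_n^{1/n}$ converges to a finite limit $\alpha\geq1$.

Fix an odd $N$ as in Theorem~\ref{thm:tangle}. A \emph{pattern} is a copy of the shadow of $P(N,N,N)$ with both strands directed from left to right. A veering knot shadow contains no pattern. Any crossing of a prime knot shadow can be replaced by a suitably rotated pattern. This preserves primality, by the previous paragraph. It also gives a knot, since the strands of a pattern join opposite corners. It adds $t=3N-1$ crossings.

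Replace $k$ crossings of a veering shadow in this way. Every pattern in the result contains an inserted crossing, and each crossing lies in boundedly many patterns. So the result contains at most $C_2k$ patterns, for a constant $C_2$. The original shadow and the chosen crossings are determined by which of these patterns were inserted. Therefore
\[v_n\binom nk\leq2^{C_2k}a_{n+tk}.\]
Take $k=\lfloor\theta n\rfloor$, so that $\binom nk\geq\theta^{-k}$. Then
\[\limsup_{n\to\infty}v_n^{1/n}\leq\alpha\,\bigl(\theta\,2^{C_2}\alpha^t\bigr)^\theta.\]
For small $\theta>0$ the right side is less than $\alpha$. So $v_n/a_n$ decays exponentially.
\end{proof}

\end{document}
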